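\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{On the spacing of the minimal Dirichlet eigenvalues of the Laplace operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\lambda_k^*$ be the infimum of the $k$'th Dirichlet eigenvalue over the open sets of unit measure in $\R^m$, and let $V_k=(\lambda_k^*)^{m/2}$. We prove that $V_{k+1}-V_k$ is bounded below by a positive constant which depends only on $m$. Hence the minimal eigenvalues are strictly increasing, and every minimiser has a spectral gap above its optimal eigenvalue of at least the order of the mean spacing. We also reverse the Wolf--Keller inequality $V_{j+k}\le V_j+V_k$, with an error $O(j^{1-1/m}\log(1+j))$ independent of $k$. It follows that the minimal eigenvalues obey a Weyl law, with the optimal P\'olya constant, in every window of indices whose length tends to infinity. No regularity or topological hypothesis is made.
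\end{abstract}

\noindent Mathematics Subject Classification (2020): 49Q10; 49R05; 35P15.

\noindent\textbf{Keywords}: Dirichlet eigenvalues, shape optimisation, spectral gaps, P\'olya's conjecture.

\section{Introduction}\label{sec1}

For an open set $\Omega\subset\R^m$ $(m\ge2)$ of finite Lebesgue measure $|\Omega|$, let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the eigenvalues of the Dirichlet Laplacian. This paper concerns the numbers
\begin{equation}\label{min}
\lambda_k^*=\inf\{\lambda_k(\Omega):\Omega\ \textup{open in}\ \R^m,\ |\Omega|\le1\}.
\end{equation}
We put $V_k=(\lambda_k^*)^{m/2}$ and $V_0=0$. By scaling, $V_k$ is the infimum of the measures of the open sets having $k$ eigenvalues in $(0,1]$. The Faber--Krahn inequality gives $V_1$, and the Krahn--Szeg\"o inequality gives $V_2=2V_1$ \cite{H}.

Bucur \cite{B} and Mazzoleni and Pratelli \cite{MP} proved that for every $k$ the infimum \eqref{min} is attained by a quasi-open set. We call any such set a minimiser, and denote it by $\Omega_{m,k}$. Every minimiser is bounded \cite{B}. Van den Berg and Iversen \cite{BI} showed that a bounded open minimiser has at most $7$ components if $k\le m+1$. Planar minimisers have been computed numerically for small $k$ in \cite{O,AF}.

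The basic structural fact about the sequence $(V_k)$ is the inequality of Wolf and Keller \cite{WK}, obtained by taking disjoint unions:
\begin{equation}\label{wk}
V_{j+k}\le V_j+V_k.
\end{equation}
Colbois and El Soufi \cite{CE} used it to bound the gaps from above, $V_{k+1}-V_k\le V_1$, and to show that
\begin{equation}\label{gamma}
\gamma_m:=\lim_{k\to\infty}\frac{V_k}{k}=\inf_{k\ge1}\frac{V_k}{k}.
\end{equation}
The Li--Yau inequality \cite{LY} gives $\gamma_m>0$. P\'olya's conjecture is the assertion that $\gamma_m=(2\pi)^m/|B_1|$, where $B_r=\{x\in\R^m:|x|<r\}$. Tang and Wang \cite{TW} have recently proved P\'olya's inequality for bounded simply connected planar domains.

Disjoint unions give no lower bound for $V_{k+j}-V_k$. For such a bound one has to remove volume from a set while losing at most $j$ eigenvalues, although the set may have many more than $j$ eigenvalues at or just below $1$. We are not aware of an earlier proof even of $\lambda_k^*<\lambda_{k+1}^*$ for general $k$. Our first result gives the order of magnitude of every gap. Here and below, $c$ and $C$ denote positive constants which depend only on $m$, and which may change from line to line.

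\begin{theorem}\label{the1}
For $m=2,3,\cdots$ and $k=1,2,\cdots$,
\begin{equation}\label{gap}
c\le V_{k+1}-V_k\le V_1 .
\end{equation}
Consequently $c\,k^{2/m-1}\le\lambda_{k+1}^*-\lambda_k^*\le C\,k^{2/m-1}$.
\end{theorem}

Since $\lambda_{k+1}(\Omega_{m,k})\ge\lambda_{k+1}^*$, we obtain the following.

\begin{corollary}\label{cor}
Every minimiser satisfies
\[
\lambda_{k+1}(\Omega_{m,k})-\lambda_k(\Omega_{m,k})\ge c\,k^{2/m-1}.
\]
In particular $\Omega_{m,k}$ has exactly $k$ eigenvalues which do not exceed $\lambda_k^*$.
\end{corollary}

Our second result gives the sharp constant for sums of consecutive gaps, uniformly in their position.

\begin{theorem}\label{the2}
For $m=2,3,\cdots$, $k=0,1,\cdots$ and $j=1,2,\cdots$,
\begin{equation}\label{window}
|V_{k+j}-V_k-\gamma_m j|\le C\,j^{1-1/m}\log(1+j).
\end{equation}
In particular
\begin{equation}\label{reverse}
V_j+V_k-C\,j^{1-1/m}\log(1+j)\le V_{j+k}\le V_j+V_k.
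\end{equation}
\end{theorem}

The limit \eqref{gamma} determines $V_{k+j}-V_k$ asymptotically only if $j$ is at least of the order of $k$. By \eqref{window}, the mean of $j$ consecutive gaps tends to $\gamma_m$ whenever $j\to\infty$, however slowly in comparison with $k$. Up to the logarithm, the error in \eqref{reverse} has the order of the boundary term in Weyl's law for a ball with $j$ eigenvalues. Thus the disjoint union of two minimisers is optimal up to an error governed by the smaller one alone.

These results do not determine $\gamma_m$, so they do not settle P\'olya's conjecture. Nor do they identify a minimiser for any $k\ge3$.

The proofs of Theorems \ref{the1} and \ref{the2} use estimates for minimisers at the scale of the wavelength, with constants independent of $k$. Let $K$ be the support of the measure $1_{\Omega_{m,k}}dx$. We call $x\in K$ an \emph{outer point} if it lies on the boundary of the convex hull of $K$. Outer points exist since $K$ is compact.

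\begin{theorem}\label{the3}
Let $x$ be an outer point of a minimiser $\Omega_{m,k}$, and let $R_k=\frac14(\lambda_k^*)^{-1/2}$. Then
\begin{enumerate}
\item[i.] $|\Omega_{m,k}\cap(x+B_r)|\ge c\,r^m$ for $0<r\le R_k$.
\item[ii.] $\displaystyle\int_0^{R_k}\left(\frac12-\frac{|\Omega_{m,k}\cap(x+B_r)|}{|B_r|}\right)^3\frac{dr}{r}\le C.$
\item[iii.] $\Omega_{m,k}$ has density $1/2$ at $x$, and the convex hull of $K$ has a $C^1$ boundary.
\end{enumerate}
\end{theorem}

Cutting a piece off a set raises its eigenvalues. In the surgery arguments of \cite{B,MP,BM} this is repaired by rescaling the whole set, and the constants depend on $k$. The main new tool here is Lemma \ref{comp}. It shows that an error of size $\delta$ in the quadratic form, made near a supporting hyperplane, can be repaired at a cost $C\delta$ in volume. This holds for arbitrary bounded sets, and for any number of eigenvalues at once.

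We prove Lemma \ref{comp} and Theorem \ref{the3} in Section \ref{sec2}. Theorems \ref{the1} and \ref{the2} are proved in Sections \ref{sec3} and \ref{sec4}.

\section{Proof of Theorem \ref{the3}}\label{sec2}

All functions are real-valued. For a bounded measurable set $\Omega$ let
\[
H(\Omega)=\{u\in H^1(\R^m):u=0\ \textup{a.e. in}\ \R^m\setminus\Omega\}.
\]
This is a closed subspace of $H^1(\R^m)$, compactly embedded in $L^2(\R^m)$. We put
\[
q(u,v)=\int(\nabla u\cdot\nabla v-uv),\qquad q(u)=q(u,u).
\]
If $E$ is a subspace of $H(\Omega)$, then
\begin{equation}\label{trial}
\dim E=k\ \textup{ and }\ q\le0\ \textup{on}\ E\quad\Longrightarrow\quad V_k\le|\Omega|.
\end{equation}
Indeed, take quasi-continuous representatives $u_1,\dots,u_k$ of a basis of $E$. The set $\bigcup_i\{u_i\ne0\}$ lies in an open set $O$ with $|O|\le|\Omega|+\eps$, where $\eps>0$ is arbitrary. A quasi-continuous $H^1$ function which vanishes outside $O$ belongs to $H_0^1(O)$ \cite[Chapter 3]{HP}. Hence $\lambda_k(O)\le1$, and $V_k\le|O|$.

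We write $x=(x_1,x')$, denote the gradient in $x'$ by $\nabla'$, and let $\R^m_+=\{x_1>0\}$. The computation in the next lemma is of the type used for Rellich identities and Carleman estimates.

\begin{lemma}\label{comp}
There is $\delta_0=\delta_0(m)>0$ with the following property. Let $\Omega\subset\R^m_+$ be bounded and measurable, let $E\subset H(\Omega)$ have dimension $k$, and let $0\le\delta\le\delta_0$. If
\begin{equation}\label{hyp}
q(u)\le\delta\int(1+|x|)^{-2m-2}\left(|\nabla u|^2+u^2\right),\qquad u\in E,
\end{equation}
then $V_k\le|\Omega|+C\delta$.
\end{lemma}

\begin{proof}
Let $b=2m$, and let $\eps,\theta\in(0,1)$ be parameters to be fixed below. Until they are fixed, constants do not depend on them. For $x_1>-1$ define
\[
y=1+x_1,\qquad\varrho=(y^4+|x'|^2)^{1/4},\qquad z=y+\eps\varrho .
\]
The function $\varrho$ is homogeneous of degree one under $(y,x')\mapsto(\tau y,\tau^2x')$, so $|\partial_1^i\partial_{x'}^\alpha\varrho|\le C\varrho^{1-i-2|\alpha|}$ for $i+|\alpha|\le3$. On $\R^m_+$ we have $\varrho\ge1$ and $1\le z\le\min\{2\varrho,3(1+|x|)\}$. Therefore on $\R^m_+$
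\begin{equation}\label{z}
1\le\partial_1z\le1+\eps,\qquad|\nabla'z|\le C\eps z^{-1},\qquad|D^nz|\le C\eps z^{1-n}\quad(n=2,3).
\end{equation}
Put
\[
g=\frac{z^{1-b}}{b-1},\qquad a=-\partial_1g=z^{-b}\partial_1z,\qquad h=\theta z^{-b-2}.
\]
By \eqref{z} we have on $\R^m_+$ that
\begin{equation}\label{gah}
|\nabla'g|\le C\eps z^{-b-1},\qquad\Delta a\le(b(b+1)+C\eps)z^{-b-2},\qquad|\Delta h|\le C\theta z^{-b-2}.
\end{equation}

For $0\le t\le1$ let $\Phi(x)=x-tg(x)e_1$. This map preserves $x'$ and is strictly increasing in $x_1$. So it is a diffeomorphism of $\{x_1>-1\}$ onto its image, with Jacobian $J=1+ta$. For $u\in H(\Omega)$ define $\tilde u\in H(\Phi(\Omega))$ by
\[
\tilde u\circ\Phi=f:=e^{-t(a+h)/2}u.
\]
The map $u\mapsto\tilde u$ is linear and injective. A change of variables gives
\[
q(\tilde u)=\int\left(J^{-1}(\partial_1f)^2+J\,\big|\nabla'f+tJ^{-1}\partial_1f\,\nabla'g\big|^2-Jf^2\right).
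\]
Let
\[
A_0=\int z^{-b-2}u^2,\qquad A_1=\int z^{-b}(\partial_1u)^2,\qquad A_2=\int z^{-b-2}|\nabla u|^2 .
\]
The quantities $a$, $h$, $\nabla a$, $\nabla h$ and $\nabla'g$ are bounded by $Cz^{-b}$, and $z^{-2b}\le z^{-b-2}$. Expanding in $t$ and integrating by parts once, we obtain
\begin{equation}\label{expand}
q(\tilde u)\le q(u)-tM+Ct^2(A_0+A_2),
\end{equation}
where
\[
M=\int\left(2a(\partial_1u)^2-2\,\partial_1u\,\nabla'g\cdot\nabla'u+h(|\nabla u|^2-u^2)-\tfrac12u^2\Delta(a+h)\right).
\]
By \eqref{gah}, and since $a\ge z^{-b}$,
\[
M\ge(2-C\eps)A_1+(\theta-C\eps)A_2-\left(\tfrac12b(b+1)+C\eps+C\theta\right)A_0 .
\]
We also have the Hardy inequality
\[
(b+1)A_0\le-\int u^2\,\partial_1(z^{-b-1})=2\int z^{-b-1}u\,\partial_1u\le2(A_0A_1)^{1/2},
\]
that is, $A_1\ge\frac14(b+1)^2A_0$. Hence for small $\eps$
\[
M\ge\left(\tfrac12(b+1)-C\eps-C\theta\right)A_0+(\theta-C\eps)A_2 .
\]
We now fix first $\theta$ and then $\eps$, depending only on $m$, so that $M\ge c(A_0+A_2)$.

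By \eqref{hyp} and \eqref{expand}, $q(\tilde u)\le(C\delta-ct+Ct^2)(A_0+A_2)$ for $u\in E$. This is non-positive if $t$ is a sufficiently large fixed multiple of $\delta$, and $\delta_0$ is sufficiently small. So by \eqref{trial}
\[
V_k\le|\Phi(\Omega)|\le|\Omega|+t\int_{\R^m_+}a .
\]
The last integral is finite, because $a\le C\varrho^{-2m}$ and $|\{x\in\R^m_+:\varrho\le T\}|\le CT^{2m-1}$.
\end{proof}

We shall use two standard facts. The first is the localisation formula
\begin{equation}\label{ims}
q(\phi u)=q(u,\phi^2u)+\int|\nabla\phi|^2u^2,
\end{equation}
valid for bounded Lipschitz $\phi$. The second is a version of harmonic replacement.

\begin{lemma}\label{repl}
Let $E\subset H(\Omega)$ have dimension $k$, with $q\le0$ on $E$. Let $X$ be a closed subspace of $H(\Omega)$ on which $q$ is coercive. Then there is $E'\subset H(\Omega)$ of dimension $k$ such that $q\le0$ on $E'$, and $q(u,\xi)=0$ for all $u\in E'$, $\xi\in X$.
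\end{lemma}

\begin{proof}
Define $Pu\in X$ by $q(Pu,\xi)=q(u,\xi)$ for all $\xi\in X$, and let $E'=(1-P)E$. For $u\in E$ we have $q(u-Pu)=q(u)-q(Pu)\le0$. Moreover $1-P$ is injective on $E$, since $E\cap X=\{0\}$.
\end{proof}

For the rest of this section $\Omega\subset\R^m_+$ is bounded and measurable. Integration along the $x_1$ direction gives
\begin{equation}\label{poin}
\int_{B_r}u^2\le r^2\int_{B_r}|\nabla u|^2
\end{equation}
for every $u\in H^1(B_r)$ which vanishes for $x_1<0$. In particular $q$ is coercive on $X=H(\Omega\cap B_{1/2})$. Let
\[
\mathcal S=\{u\in H(\Omega):q(u,\xi)=0\ \textup{for all}\ \xi\in X\}.
\]
For $0<r\le1/2$ we put
\begin{gather*}
I_r(u,v)=r^{1-m}\int_{\partial B_r}uv,\qquad I_r(u)=I_r(u,u),\qquad D_r(u)=r^{2-m}\int_{B_r}|\nabla u|^2,\\
\nu(r)=|\Omega\cap B_r|,\qquad\eta(r)=\frac12-\frac{\nu(r)}{|B_r|}\ge0 .
\end{gather*}
The function $r\mapsto I_r(u)$ is locally absolutely continuous, with derivative $2r^{1-m}\int_{\partial B_r}u\,\partial_ru$. If $u\in\mathcal S$ we may take $\xi=\psi(|x|)u$, where $\psi$ is Lipschitz and vanishes on $[1/2,\infty)$. This gives $\int_{\partial B_r}u\,\partial_ru=\int_{B_r}(|\nabla u|^2-u^2)$ for a.e. $r<1/2$. So by \eqref{poin}
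\begin{equation}\label{freq}
r\frac{d}{dr}I_r(u)\ge2(1-r^2)D_r(u),\qquad u\in\mathcal S,\quad\textup{a.e. }r\in(0,1/2).
\end{equation}
In particular $I_r(u)$ is non-decreasing in $r$.

\begin{lemma}\label{cut}
Let $E\subset\mathcal S$ have dimension $k$, with $q\le0$ on $E$. Let $0<\rho<r\le1/4$ and $\mu>0$, and suppose that $I_r\le\mu I_{1/2}$ on $E$. Then
\[
V_k\le|\Omega|-\nu(\rho)+\frac{C\mu r^{m-1}}{r-\rho}.
\]
\end{lemma}

\begin{proof}
Put $\tau=\mu r^{m-1}/(r-\rho)$. Let $\chi$ equal $0$ on $B_\rho$ and $1$ outside $B_r$, and be affine in $|x|$ in between. Multiplication by $\chi$ is injective on $E$, since $\mathcal S\cap X=\{0\}$. For $u\in E$ we have $(1-\chi^2)u\in X$. Hence by \eqref{ims}, the monotonicity of $I_r$, and the trace inequality,
\[
q(\chi u)=q(u)+\int|\nabla\chi|^2u^2\le\tau I_{1/2}(\chi u)\le C\tau\int_{B_{1/2}}\left(|\nabla(\chi u)|^2+(\chi u)^2\right).
\]
If $\tau$ is below a constant depending only on $m$, we apply Lemma \ref{comp} to $\Omega\setminus B_\rho$ and $\chi E$. Otherwise $\nu(\rho)\le C\tau$, and the assertion follows from \eqref{trial}.
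\end{proof}

Let $Y$ be the positive multiple of $\max\{x_1,0\}/|x|$ with $I_r(Y)=1$.

\begin{lemma}\label{stek}
For $u\in H(\Omega)$ and $0<r\le1/2$,
\begin{enumerate}
\item[(i)] $D_r(u)\ge2I_r(u)-I_r(u,Y)^2$,
\item[(ii)] $D_r(u)\ge(1+c\,\eta(r)^3)I_r(u)$,
\item[(iii)] $\nu(r)^{1/m}D_r(u)\ge c\,r\,I_r(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequalities are scale invariant, so we take $r=1$ and drop the index. On $B_1$ write $u=\alpha p+v$, where $p=|x|Y$ and $\alpha=I(u,Y)$. The function $p$ is linear on the half ball, and $v$ vanishes for $x_1<0$. Hence by Green's formula
\[
I(u)=\alpha^2+I(v),\qquad D(u)=\alpha^2+D(v).
\]
Extend $v$ from the half ball to a function which is odd in $x_1$. Its trace on $\partial B_1$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. So $D(v)\ge2I(v)$ by Dirichlet's principle. This proves (i).

On $(B_1\cap\R^m_+)\setminus\Omega$, a set of measure $\eta|B_1|$, we have $v=-\alpha p$. The integral of $x_1^2$ over any subset of $B_1$ with this measure is at least $c\eta^3$. So $D(v)\ge c\eta^3\alpha^2$ by \eqref{poin}. Combining the two lower bounds for $D(v)$ gives $D(u)-I(u)\ge\frac12D(v)\ge c\eta^3I(u)$, which is (ii).

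For (iii) all norms are taken over $B_1$. By \eqref{poin}, $\|u^2\|_{W^{1,1}}\le C\|u\|_2\|\nabla u\|_2$. The H\"older and Sobolev inequalities give
\[
\|u\|_2^2\le\nu^{1/m}\|u^2\|_{m/(m-1)}\le C\nu^{1/m}\|u\|_2\|\nabla u\|_2 .
\]
The trace inequality in $W^{1,1}$ now gives $I(u)\le C\|u\|_2\|\nabla u\|_2\le C\nu^{1/m}D(u)$.
\end{proof}

Given a minimiser $\Omega_{m,k}$ and an outer point, we dilate by $(\lambda_k^*)^{1/2}$, apply an isometry which takes the outer point to the origin, and discard a null set. We obtain a bounded set $\Omega\subset\R^m_+$ such that $|\Omega|=V_k$, $\nu(r)>0$ for all $r>0$, and $q\le0$ on a $k$-dimensional subspace of $H(\Omega)$. We call $\Omega$ a \emph{normalised minimiser of index $k$}.

\begin{proof}[Proof of Theorem \ref{the3}]
Let $\Omega$ be the normalised minimiser. The radius $R_k$ becomes $1/4$. By Lemma \ref{repl} there is $E\subset\mathcal S$ of dimension $k$ on which $q\le0$. Since $|\Omega|=V_k$, Lemma \ref{cut} shows that for $0<\rho<r\le1/4$
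\begin{equation}\label{minimal}
I_r\le\mu I_{1/2}\ \textup{on}\ E\quad\Longrightarrow\quad\nu(\rho)\le\frac{C\mu r^{m-1}}{r-\rho}.
\end{equation}
By \eqref{freq} and Lemma \ref{stek}(ii) we have on $E$ that
\begin{equation}\label{decay}
I_r\le Cr^2\exp\left(-c\int_r^{1/2}\eta(s)^3\,\frac{ds}{s}\right)I_{1/2}.
\end{equation}

(i) We use a De Giorgi iteration. Fix $r\le1/4$, and let $r/2\le\rho<\rho+2d\le r$. Integrating \eqref{freq} over $(\rho+d,\rho+2d)$ with Lemma \ref{stek}(iii), and then using \eqref{decay}, we obtain on $E$ that
\[
I_{\rho+d}\le Cr^2\exp\left(-c\,d\,\nu(\rho+2d)^{-1/m}\right)I_{1/2}\le Cr^2d^{-2m}\nu(\rho+2d)^2I_{1/2}.
\]
Hence by \eqref{minimal}
\[
\nu(\rho)\le Cr^{m+1}d^{-2m-1}\nu(\rho+2d)^2 .
\]
The numbers $\nu_n=r^{-m}\nu(r(1+2^{-n})/2)$ therefore satisfy $\nu_{n+1}\le C_0\Lambda^n\nu_n^2$, where $\Lambda=2^{2m+1}$ and $C_0=C_0(m)$. If $\nu_0\le(C_0\Lambda)^{-1}$, then $\nu_n\le\Lambda^{-n}\nu_0$ by induction. This gives $\nu(r/2)=0$, which is impossible. So $\nu(r)\ge(C_0\Lambda)^{-1}r^m$.

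(ii) By (i), \eqref{minimal} and \eqref{decay},
\[
c\,r^m\le\nu(r/2)\le Cr^m\exp\left(-c\int_r^{1/2}\eta(s)^3\,\frac{ds}{s}\right).
\]
Divide by $r^m$ and let $r\to0$.

(iii) Since $r^m\eta(r)$ is non-decreasing, $\eta(s)\ge2^{-m}\eta(r)$ for $r\le s\le2r$. So (ii) implies that $\eta(r)\to0$ as $r\to0$, and the density is $1/2$. In particular $K$ has only one supporting hyperplane at each outer point. Any boundary point of the convex hull is a convex combination, with positive weights, of points of $K$. Every supporting hyperplane through it contains these points, and is therefore unique. A convex body with a unique supporting hyperplane at each boundary point has a $C^1$ boundary.
\end{proof}

\section{Proof of Theorem \ref{the1}}\label{sec3}

By Theorem \ref{the3}, removing a ball of radius $r$ at an outer point saves a volume of order $r^m$. We show that after sacrificing a single trial function the repair costs only $O(r^{m+1})$. The method of estimating the growth of a Gram determinant comes from the dimension bounds for spaces of harmonic functions; see Li and Wang \cite{LW}. We keep the notation of Section \ref{sec2}.

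\begin{lemma}\label{one}
Let $E\subset\mathcal S$ have finite dimension, and let $0<r\le1/4$. Then $I_r\le16r^3I_{1/2}$ on a subspace of $E$ of codimension at most one.
\end{lemma}

\begin{proof}
If not, the quadratic form $I_r-16r^3I_{1/2}$ is positive definite on a two-dimensional subspace $F\subset E$. Let $G(s)$ be the Gram matrix of $I_s$ in a fixed basis of $F$. It is positive definite for $r\le s\le1/2$ by monotonicity, and
\begin{equation}\label{det}
\det G(r)\ge256\,r^6\det G(1/2).
\end{equation}
If $u_1,u_2$ is an $I_s$-orthonormal basis of $F$, then Lemma \ref{stek}(i) and Bessel's inequality give
\[
D_s(u_1)+D_s(u_2)\ge4-I_s(u_1,Y)^2-I_s(u_2,Y)^2\ge3 .
\]
For a.e. $s$, inequality \eqref{freq} holds for all $u\in F$ simultaneously. Hence
\[
\frac{d}{ds}\log\det G(s)=\operatorname{tr}\left(G(s)^{-1}G'(s)\right)\ge\frac{6(1-s^2)}{s}.
\]
Integration gives $\det G(r)\le64e^{3/4}r^6\det G(1/2)$. This contradicts \eqref{det}, since $e^{3/4}<4$.
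\end{proof}

\begin{proof}[Proof of Theorem \ref{the1}]
Let $\Omega$ be a normalised minimiser of index $k+1$. By Lemma \ref{repl} there is a subspace of $\mathcal S$ of dimension $k+1$ on which $q\le0$. For $0<r\le1/4$, Lemma \ref{one} provides a $k$-dimensional subspace of it on which $I_r\le16r^3I_{1/2}$. By Lemma \ref{cut} with $\rho=r/2$, and Theorem \ref{the3}(i),
\[
V_k\le V_{k+1}-\nu(r/2)+Cr^{m+1}\le V_{k+1}-c\,r^m+Cr^{m+1}.
\]
Choosing $r$ small, depending only on $m$, proves the lower bound in \eqref{gap}. The upper bound is \eqref{wk} with $j=1$. The bounds for $\lambda_{k+1}^*-\lambda_k^*$ follow by the mean value theorem, since $\gamma_mk\le V_k\le V_1k$.
\end{proof}

\section{Proof of Theorem \ref{the2}}\label{sec4}

For $x\ge0$ let $N(x)=\max\{k\ge0:V_k\le x\}$. By \eqref{wk} and \eqref{gamma},
\begin{equation}\label{N}
N(a+b)\ge N(a)+N(b),\qquad N(x)\le\frac{x}{\gamma_m},\qquad\lim_{x\to\infty}\frac{N(x)}{x}=\frac1{\gamma_m}.
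\end{equation}
We shall cut a cube of side $\ell$ out of a minimiser. Throughout this section $\ell\ge\ell_0$, where $\ell_0=\ell_0(m)$ is sufficiently large, and
\[
w=(4m+6)\log\ell\in[4,\ell].
\]
Let $Q_p=p+(-\ell/2,\ell/2)^m$, and $S_p=\{x:\operatorname{dist}(x,\partial Q_p)<w\}$.

\begin{lemma}\label{cube}
There are $c_1,C_1>0$, depending only on $m$, such that for every normalised minimiser $\Omega$ there is $p\in\R^m$ with
\begin{equation}\label{good}
|p|\le\ell^2,\qquad|\Omega\cap Q_p|\ge c_1,\qquad|\Omega\cap S_p|\le C_1\frac{w}{\ell}\,|\Omega\cap Q_p| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega(x)=e^{-|x|/\ell}$ and $Z=\int_\Omega\omega$. By Theorem \ref{the3}(i), $Z\ge c$. For $x\in Q_p\cup S_p$ we have $c\le\omega(x)/\omega(p)\le C$. So by Fubini's theorem
\[
\int\omega(p)|\Omega\cap Q_p|\,dp\ge c\,\ell^mZ,\qquad\int\omega(p)|\Omega\cap S_p|\,dp\le Cw\ell^{m-1}Z .
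\]
The points $p$ which violate the three conditions in \eqref{good} contribute to the first integral at most
\[
\ell^m\int_{|p|>\ell^2}\omega(p)\,dp,\qquad Cc_1\ell^m,\qquad CC_1^{-1}\ell^mZ
\]
respectively. The first of these tends to $0$ as $\ell\to\infty$. If $c_1$ is small, and $C_1$ and $\ell_0$ are large, their sum is less than the whole integral.
\end{proof}

The next proof uses an exponential weight in the manner of Agmon \cite{A}. The positivity which that method requires is obtained by imposing linear constraints.

\begin{lemma}\label{split}
For every $x\ge V_1$ there is $\alpha$ with $c_1\le\alpha\le\min\{x,\ell^m\}$ such that
\begin{equation}\label{step}
N(x)\le N(\alpha+\ell^{-1})+N(x-\alpha+\ell^{-1})+C\alpha\,\frac{\log\ell}{\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Let $k=N(x)$, and let $\Omega$ be a normalised minimiser of index $k$. Then $|\Omega|\le x$. Take $p$ from Lemma \ref{cube}, and put $Q=Q_p$, $S=S_p$, $d=\operatorname{dist}(\cdot,\partial Q)$ and $\alpha=|\Omega\cap Q|$.

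Let $X=H(\Omega\cap S)$. Let $X_-$ be the span of the eigenfunctions of the Dirichlet integral on $X$ with eigenvalue at most $2$, and let $X_+$ be its $L^2$-orthogonal complement in $X$. By \eqref{trial}, scaling, and \eqref{good},
\begin{equation}\label{n}
n:=\dim X_-\le N\left(2^{m/2}|\Omega\cap S|\right)\le C\alpha\,\frac{\log\ell}{\ell}.
\end{equation}
On $X_+$ the form $q$ is coercive, and $q(u)\ge\int u^2$. Let $\phi=\max\{e^{(w-d)/2}-1,0\}$, which vanishes outside $S$. We apply Lemma \ref{repl} with $X_+$, and then impose the $2n$ linear conditions
\[
q(u,\xi)=0,\qquad\int\phi u\xi=0\qquad(\xi\in X_-).
\]
This gives $E\subset H(\Omega)$ with $\dim E\ge k-2n$, such that every $u\in E$ satisfies
\[
q(u)\le0,\qquad q(u,\xi)=0\ \textup{ for all }\xi\in X,\qquad\phi u\in X_+ .
\]

Let $u\in E$. By \eqref{ims},
\[
\int\phi^2u^2\le q(\phi u)=\int|\nabla\phi|^2u^2\le\frac14\int_S(\phi+1)^2u^2\le\frac12\int_S(\phi^2+1)u^2 .
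\]
So $\int\phi^2u^2\le\int_Su^2$. Since $\phi\ge\frac12e^{(w-1)/2}$ on $\{d<1\}$, it follows that
\[
\int_{\{d<1\}}u^2\le4e^{1-w}\int_Su^2\le\frac12\int_Su^2 .
\]
Put $\chi=\min\{d,1\}$. Then $\int_Su^2\le2\int_S(\chi u)^2$, and $(1-\chi^2)u\in X$. A second use of \eqref{ims} gives
\[
q(\chi u)=q(u)+\int|\nabla\chi|^2u^2\le8e^{1-w}\int_S(\chi u)^2 .
\]

Multiplication by $\chi$ is injective. Since $\chi1_Q$ is Lipschitz, $\chi E$ lies in $H(\Omega\cap Q)\oplus H(\Omega\setminus Q)$. The form $q(v)-8e^{1-w}\int_Sv^2$ on this space is the orthogonal sum of its restrictions to the two summands. Let $k'$ and $k''$ be the numbers of non-positive eigenvalues of these restrictions. By the min-max principle,
\begin{equation}\label{count}
k'+k''\ge k-2n .
\end{equation}
Since $S\subset B_{2\ell^2}$, the two corresponding spectral subspaces satisfy \eqref{hyp} with
\[
\delta=8e^{1-w}(1+2\ell^2)^{2m+2}\le C\ell^{-2}.
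\]
Hence for $\ell_0$ large, Lemma \ref{comp} gives $V_{k'}\le\alpha+\ell^{-1}$ and $V_{k''}\le x-\alpha+\ell^{-1}$. Together with \eqref{n} and \eqref{count} this proves \eqref{step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the2}]
Let $\kappa(s)=s^{-1/m}\log s$. Let $s_0=s_0(m)\ge V_1$ be sufficiently large. In particular $\kappa$ is decreasing on $[s_0,\infty)$. We first show that the following hold for every $s\ge s_0$.
\begin{enumerate}
\item[(a)] For every $x\ge s$ there is $\beta\in[c_1/2,s]$ with
$N(x)-N(x-\beta)\le\beta(\gamma_m^{-1}+C\kappa(s))$.
\item[(b)] There is $\beta\in[c_1/2,s]$ with $N(\beta)\ge\beta(\gamma_m^{-1}-C\kappa(s))$.
\end{enumerate}
Define $\ell$ by $\ell^m=s/2$, and let
\[
\sigma=\sup\{N(t)/t:c_1/2\le t\le s\}\le\gamma_m^{-1}.
\]
Given $x\ge V_1$, take $\alpha$ from Lemma \ref{split}, and put $\beta=\alpha-\ell^{-1}$. Both $\beta$ and $\alpha+\ell^{-1}$ lie in $[c_1/2,s]$. Hence $N(\alpha+\ell^{-1})\le\sigma\beta+C\beta/\ell$, and \eqref{step} gives
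\begin{equation}\label{iter}
N(x)-N(x-\beta)\le\beta(\sigma+C\kappa(s)).
\end{equation}
This proves (a). Next we iterate \eqref{iter}, with $s$ fixed, until the argument falls into $[0,V_1)$, where $N$ vanishes. We obtain $N(x)\le x(\sigma+C\kappa(s))$. Letting $x\to\infty$ gives $\sigma\ge\gamma_m^{-1}-C\kappa(s)$, which proves (b).

Now let $a,b\ge0$. Consider a sequence $t_1=a$, $t_{i+1}=t_i-\beta_i$, with $\beta_i\in[c_1/2,t_i]$, continued as long as $t_i\ge s_0$. It ends at some $t_n\in[0,s_0)$. Since $\kappa$ is decreasing,
\begin{equation}\label{sum}
\sum_{i<n}\beta_i\kappa(t_i)\le\int_0^a\kappa(\max\{t,s_0\})\,dt\le C\mathcal E(a),
\end{equation}
where $\mathcal E(a)=(2+a)^{1-1/m}\log(2+a)$.

First choose $\beta_i$ by (a), with $s=t_i$ and $x=b+t_i$. By Theorem \ref{the1}, $N(b+t_n)-N(b)\le C$. Summing over $i$ and using \eqref{sum}, we obtain
\[
N(a+b)-N(b)\le\gamma_m^{-1}a+C\mathcal E(a).
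\]
Next choose $\beta_i$ by (b), with $s=t_i$. By \eqref{N} and \eqref{sum},
\[
N(a+b)-N(b)\ge\sum_{i<n}N(\beta_i)\ge\gamma_m^{-1}(a-s_0)-C\mathcal E(a).
\]
Therefore
\[
|N(a+b)-N(b)-\gamma_m^{-1}a|\le C\mathcal E(a).
\]

Finally take $b=V_k$ and $a=V_{k+j}-V_k$, so that $a\le jV_1$. By Theorem \ref{the1}, $N(V_i)=i$ for all $i$. Hence $N(a+b)-N(b)=j$, and \eqref{window} follows. Comparing \eqref{window} with its case $k=0$ gives the first inequality in \eqref{reverse}. The second is \eqref{wk}.
\end{proof}

\end{document}
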